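\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\ff}{\mathfrak f}
\newcommand{\CN}{\mathcal N}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\HF}{\operatorname{HF}}

\begin{document}

\title[Contact Conley conjecture and superlinear growth]{The Conley Conjecture for Reeb Flows and Superlinear Growth of Closed Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a pre-quantization circle bundle whose base is symplectically aspherical and has torsion-free fundamental group. We prove that every Reeb flow on it has at least $C\,T^{3/2}/\ln T$ simple closed orbits of period at most $T$, for all large $T$. The previously known bound was of order $T/\ln T$ and required a non-degeneracy assumption. The new bound also holds for Hamiltonian diffeomorphisms of closed symplectically aspherical manifolds and for low energy levels of non-vanishing magnetic fields on surfaces of genus at least two.
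\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we prove the contact Conley conjecture for all Reeb flows, however degenerate, on pre-quantization circle bundles over symplectically aspherical manifolds with torsion-free fundamental group. We also show that the number of simple closed orbits grows at least as $T^{3/2}/\ln T$ with the period $T$.

The model for such results is the Hamiltonian Conley conjecture. A Hamiltonian diffeomorphism of a closed symplectically aspherical manifold with finitely many fixed points has a simple periodic orbit of every large prime period. This is due to Salamon and Zehnder \cite{SZ} in the weakly non-degenerate case, to Hingston \cite{Hi} for tori and to Ginzburg \cite{Gi} in general; see \cite{GG09,He,BSWX} for other classes of manifolds. One orbit for each prime gives a lower bound of order $T/\ln T$. More is known in low dimensions, for instance for surface maps \cite{LeC} and for geodesics on the two-sphere \cite{Al}. Whether the growth is always at least quadratic for Hamiltonian diffeomorphisms of aspherical manifolds is among the questions collected in \cite{OP}.

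The contact version of the conjecture was introduced by Ginzburg, G\"urel and Macarini in \cite{GGM15} and refined in \cite{GGM18}. Using cylindrical and linearized contact homology, they found infinitely many closed orbits for contact forms satisfying an index condition. Under an additional weak non-degeneracy condition, they obtained a simple orbit in every large prime power of the fiber class, and hence growth of order $T/\ln T$. Ginzburg and Shon \cite{GS} reproved the non-degenerate case by means of symplectic homology. The degenerate case rests on a theorem about symplectically degenerate maxima from \cite{GHHM}, which uses contact homology and gives no growth rate. Recently Fernandes and Pering \cite{FP} derived growth of order $T/\ln T$ from a symplectically degenerate maximum with non-torsion homology class in a Liouville domain. This does not apply to the fiber of a pre-quantization bundle, whose homology class is torsion.

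To get beyond one orbit per prime, we show that a single homologically visible orbit with non-zero mean index $\Delta_0$ forces many others. For a prime $p$, Smith theory produces bars of total length proportional to $p$ in the Floer homology of the $p$th iteration. If there are few orbits, then these bars have degrees close to $p\Delta_0$. A bar of length $\ell$ survives, with the same degree, in a number of neighboring iterations proportional to $\ell$. Since $\Delta_0\neq0$, distant primes contribute in different degrees, and their contributions add up.

The ingredients of this argument have earlier sources. Smith theory in fixed point Floer homology is taken from Seidel \cite{Se} and Shelukhin and Zhao \cite{ShZ}, and the resulting growth of total bar length was exploited by Shelukhin \cite{Sh}. The comparison of neighboring prime iterations comes from G\"urel \cite{Gu}. What is added here is the localization of the bars by degree and the count based on it. We work with Hamiltonian Floer homology throughout and do not use contact homology.

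\section{Main results}

\subsection{Closed Reeb orbits on pre-quantization circle bundles}
Let $(M^{2n},\omega)$, $n\geq1$, be a closed connected symplectic manifold with $[\omega]$ integral. Let $\pi\colon P\to M$ be a principal bundle for $S^1=\R/\Z$ with a connection form $\alpha_0$ such that $d\alpha_0=\pi^*\omega$. We write $R_0$ for the generator of the action, $\xi=\ker\alpha_0$ for the contact structure and $\ff$ for the free homotopy class of the fiber. A contact form $\alpha$ \emph{supports} $\xi$ if it is the product of $\alpha_0$ and a positive function. Denote by $\CN_\alpha(T)\in[0,\infty]$ the number of simple closed Reeb orbits of $\alpha$ with period at most $T$ and contractible projection to $M$.

\begin{Theorem}\label{thm:main}
Assume that
\begin{itemize}
\item[(i)] $[\omega]$ and $c_1(TM)$ vanish on $\pi_2(M)$, and
\item[(ii)] $\pi_1(M)$ is torsion-free.
\end{itemize}
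Let $\alpha$ be any contact form supporting $\xi$.
\begin{itemize}
\item[(a)] There is a constant $C>0$ such that for all large $T$
$$
\CN_\alpha(T)\geq C\,\frac{T^{3/2}}{\ln T}.
$$
\item[(b)] If the class $\ff$ contains only finitely many closed Reeb orbits, then $\ff^p$ contains a simple closed Reeb orbit for every large prime $p$.
\end{itemize}
\end{Theorem}

\subsection{Discussion: hypotheses and growth rate}\label{sec:disc}
In \cite[Theorem 2.1]{GGM15} the base is aspherical and $c_1(\xi)$ is atoroidal. These conditions imply (i) and (ii). That theorem also requires $\alpha$ to be index--admissible and, for the analogue of (b), the orbits in $\ff$ to be weakly non-degenerate. Both requirements are removed here. To our knowledge, part (a) is new for non-degenerate forms as well. We do not claim that the exponent $3/2$ is optimal, and the question of quadratic growth remains open.

We will use the following facts from \cite[Section 4.1]{GGM15}. By (i), the classes $\ff^k$, $k\in\Z$, are distinct, and they are exactly the classes with contractible projection. By (ii), if the $j$th iterate of a loop lies in $\ff^k$, then $j$ divides $k$ and the loop lies in $\ff^{k/j}$. This is the only use of (ii).

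\subsection{Hamiltonian diffeomorphisms and magnetic flows}
The proof of Theorem \ref{thm:main} also sharpens the Hamiltonian Conley conjecture.

\begin{Theorem}\label{thm:ham}
Let $\varphi$ be a Hamiltonian diffeomorphism of a closed symplectic manifold of positive dimension satisfying (i). Then, for some $C>0$ and all large $T$, the map $\varphi$ has at least $C\,T^{3/2}/\ln T$ periodic orbits of minimal period at most $T$.
\end{Theorem}

Next, consider a closed oriented Riemannian surface of genus at least two with a nowhere vanishing magnetic field. It is shown in \cite[Section 4.4]{GGM15} that on each low energy level the twisted geodesic flow is a time change of a Reeb flow on a pre-quantization bundle over the surface. Thus Theorem \ref{thm:main} has the following consequence.

\begin{Corollary}
On each sufficiently low positive energy level, the twisted geodesic flow has at least $C\,T^{3/2}/\ln T$ simple closed orbits with contractible projection and period at most $T$, for some $C>0$ and all large $T$.
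\end{Corollary}

\section{Preliminaries: Floer homology}

\subsection{Floer homology in the classes $\ff^k$}\label{sec:floer}
For $0<r_-<r_+$, set
$$
X=(r_-,r_+)\times P,\qquad \lambda=r\alpha_0 .
$$
Collapsing the fibers over $r=r_\pm$ compactifies $(X,d\lambda)$ to a closed symplectic manifold $Z$. This is a sphere bundle over $M$, and $X$ is the complement of two sections $Z_\pm$. The function $r$ is smooth on $Z$ and generates the circle action $\psi_t$. Fix an invariant compatible almost complex structure $J_0$ on $Z$ which preserves $\xi$ and the fibers and covers an almost complex structure on $M$. The sections $Z_\pm$ are $J_0$-holomorphic. There is a function $\sigma(r)$ on $X$, proportional to the logarithm of the modulus of the fiber coordinate, such that $d\sigma\circ J_0=-\alpha_0$ and $\sigma\to\pm\infty$ as $r\to r_\pm$. All almost complex structures below are compatible and equal to $J_0$ near $Z_\pm$.

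Our conventions are $i_{X_G}d\lambda=-dG$ and
$$
\mathcal A_G(\gamma)=\int_\gamma\lambda-\int_0^1G_t(\gamma(t))\,dt .
$$
The Floer differential decreases the action and lowers the Conley--Zehnder index by one. A non-degenerate minimum of a $C^2$-small Hamiltonian has index equal to half the dimension. Since $TX\cong\C\oplus\pi^*TM$, a disk bounded by the projection of a loop in $\ff^k$ trivializes $TX$ and $\xi$ along the loop. By (i), the resulting indices do not depend on the disk. The mean index $\Delta$ of a closed Reeb orbit is then homogeneous under iteration. Floer complexes are defined over $\Z$ with the standard orientations, and we take coefficients in a field.

Fix $k\geq1$. A one-periodic Hamiltonian on $Z$ is \emph{admissible} if near $Z_\pm$ it has the form $a_\pm(t)r+b_\pm(t)$ with $\int a_\pm\,dt<k$. Its one-periodic orbits in $X$ in the class $\ff^k$ stay away from $Z_\pm$. The next lemma uses positivity of intersections in the manner of \cite{GS}.

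\begin{Lemma}\label{lem:compact}
For a compact family of admissible Floer data, possibly depending on $s$, the solutions $u\colon\R\times S^1\to X$ of $\p_su+J(\p_tu-X_G)=0$ which have uniformly bounded energy and are asymptotic to orbits in $\ff^k$ lie in a compact subset of $X$.
\end{Lemma}

\begin{proof}
Let $u_j$ be a sequence of solutions, viewed as maps to $Z$. Suppose that a non-constant holomorphic sphere bubbles off. By (i), it is not contained in $Z_\pm$. Away from the point $\infty$ it is a limit of maps to $X$, so by positivity of intersections it can meet $Z_+\cup Z_-$ only at $\infty$. Its intersection numbers with $Z_+$ and $Z_-$ are equal, because the dual classes differ by $\pm\pi^*[\omega]$. Hence it misses both sections, which contradicts the exactness of $X$. The derivatives of $u_j$ are therefore uniformly bounded.

Suppose that $u_j(s_j,t_j)$ approaches $Z_\pm$. After translation, a subsequence converges on compact sets to a solution $u$ meeting $Z_\pm$. The Hamiltonian vector field vanishes on $Z_\pm$, and positivity of intersections for the graph of $u$ shows that $u$ is contained in $Z_\pm$. It is then a holomorphic cylinder of finite energy in $M$, and so it is constant by (i). Thus a loop $u_j(s,\cdot)$ which comes close to $Z_\pm$ is $C^1$-close to a point of $Z_\pm$. Such a loop winds $k$ times around the fiber, since the classes $\ff^l$ are distinct. Setting $m_j(s)=\int\sigma(u_j(s,t))\,dt$, we get for these values of $s$
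$$
m_j'(s)=\int_0^1\big(\alpha_0(\p_tu_j)-a_\pm\big)\,dt=k-\int_0^1a_\pm\,dt+o(1)>0 .
$$
On the other hand, $|m_j(s_j)|\to\infty$, while the limits of $m_j$ as $s\to\pm\infty$ are uniformly bounded. Hence $m_j$ has a critical point at which $|m_j|$ is large. This is a contradiction.
\end{proof}

Consequently, counting solutions in $X$ defines the filtered Floer homology $\HF^I_*(G;\ff^k)$ with its usual properties. Endpoints of action intervals $I$ are always taken outside the relevant action spectra, which are closed and have measure zero. For $\ell\geq0$ there is a natural \emph{shift map} $\HF^I\to\HF^{I+\ell}$. For $G\leq G'$ there is a continuation map $\HF^I(G)\to\HF^I(G')$. It is an isomorphism if the endpoints of $I$ avoid the spectrum along a monotone homotopy from $G$ to $G'$.

An isolated compact connected set $S$ of orbits has local Floer homology $\HF_*(G,S)$; see \cite{Gi,McL}. It is a direct summand of $\HF^I_*(G)$ when $I$ is a short interval around the action of $S$. For a Morse--Bott minimum $S$ with trivial normal bundle and small Hessian, it is the homology of $S$, with the top class in degree $n+1$; see \cite{Po}.

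\subsection{The Hamiltonian of a contact form}\label{sec:H}
Let $s_-$ and $s_+$ be the minimum and maximum of $\alpha(R_0)$. Set $\rho=r/\alpha(R_0)$, so that $\lambda=\rho\alpha$. Fix $b>s_+$ such that no multiple $kb$ is the period of a closed Reeb orbit. For a large $\rho_1$, choose a smooth function $h$ such that
\begin{itemize}
\item $h=0$ on $(0,1]$, $h''>0$ on $(1,2)$ and $h'(2)=b$;
\item $h''<0$ on $(2,\rho_1)$, $h$ is constant on $[\rho_1,\infty)$ and $h(\rho_1)>s_+\rho_1$.
\end{itemize}
Take $r_-<s_-$ and $r_+>s_+\rho_1$. For the rest of the paper, set
$$
H=h(\rho),\qquad V^I_d(k)=\HF^I_d(kH;\ff^k).
$$

Let $Y_k$ be the set of closed Reeb orbits in $\ff^k$, simple or not, with period less than $kb$. Each $y\in Y_k$ gives two circles of one-periodic orbits of $kH$: a circle $S_y^+$ on a level where $h''>0$ and a circle $S^-_y$ on a level where $h''<0$. There are no other orbits of $kH$ in $\ff^k$.

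Assume that $Y_k$ is finite, so that these circles are isolated. The linearized flow along $S_y^\pm$ is the direct sum of the linearized Reeb flow and a shear, whose sign is that of $h''$. By the standard estimate of \cite{SZ}, the orbits into which the circles split under a small non-degenerate perturbation have indices $\mu$ with
\begin{equation}\label{eq:index}
-n\leq\mu-\Delta(y)\leq n+1\ \text{ for }S_y^+,\qquad
-n-1\leq\mu-\Delta(y)\leq n\ \text{ for }S_y^- .
\end{equation}
If $V_d^I(k)\neq0$ for some $I$, then one of the circles has non-zero local homology in degree $d$. In particular, $|\Delta(y)-d|\leq n+1$ for some $y\in Y_k$.

Let $\varphi_y$ be the return map of $y$, and let $\HF_*(\varphi_y)$ be its local Floer homology. With rational coefficients,
\begin{equation}\label{eq:return}
\dim\HF_d(kH,S_y^+)\leq\dim\HF_d(\varphi_y)+\dim\HF_{d-1}(\varphi_y).
\end{equation}
This is \cite[Lemma 3.4]{McL}. For simple orbits equality holds by \cite[Theorem 1.1]{Fe}. The inequality for an iterated orbit also follows from that case, by transfer from the cyclic cover of a tubular neighborhood in which the orbit becomes simple.

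\subsection{Tate homology}\label{sec:tate}
Let $p$ be an odd prime and let $G$ be a one-periodic Hamiltonian whose $p$th iteration $pG_{pt}$ is non-degenerate. Let $(C,\p)$ be the Floer complex of this iteration over $\F_p$. Set $\Lambda=\F_p((u))\oplus\vartheta\,\F_p((u))$. The action of $\Z_p$ on loops by rotation gives rise to the \emph{Tate complex} $\hat C=C\otimes\Lambda$; see \cite{Se,ShZ}. Its differential $\hat\p$ is $\F_p((u))$-linear. It counts Floer solutions for almost complex structures parametrized by gradient lines in $S^\infty$, and it has two properties that we need.
\begin{itemize}
\item[(T1)] It does not increase the action.
\item[(T2)] On each of the two summands of $\hat C$, it equals $\pm\p$ plus terms which do not decrease the Conley--Zehnder index.
\end{itemize}
Indeed, constant gradient lines contribute $\pm\p$, and lines between critical points of index difference $i\geq1$ contribute operators of degree $i-1$. The construction uses the ambient manifold only through compactness. By Lemma \ref{lem:compact}, it applies in $X$ to the classes $\ff^k$.

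Fix $m\geq1$, and let $S$ be an isolated circle of orbits of $pmH$ in $\ff^{pm}$. A small one-periodic perturbation of $mH$ gives a local Tate complex, whose homology $\widehat{\HF}(S)$ depends only on the germ of $H$. Either $\Z_p$ acts freely on $S$, or $S$ consists of the $p$th iterates of the loops of a circle $S'$ of orbits of $mH$. In the latter case we call $S$ \emph{fixed}, and $S'$ lies in $\ff^m$ by Section \ref{sec:disc}. We have
\begin{equation}\label{eq:tate}
\widehat{\HF}(S)=0\ \text{ if $S$ is free},\qquad
\widehat{\HF}(S)\cong\HF(mH,S';\F_p)\otimes\Lambda\ \text{ if $S$ is fixed}.
\end{equation}

This is a local form of \cite[Theorem 1]{ShZ}. That theorem states that, for a Hamiltonian diffeomorphism $\varphi$ of a closed symplectically aspherical manifold and a generic interval $I$, the Tate homology of $\varphi^p$ in the interval $pI$ is isomorphic to $\HF^I(\varphi;\F_p)\otimes\Lambda$. To deduce \eqref{eq:tate}, embed a neighborhood of the circle underlying $S$ symplectically into a ball in a torus, and extend $mH$ to the torus. After a generic one-periodic perturbation away from this circle, all other $p$-periodic orbits are non-degenerate and have action different from that of $S$. Now apply the theorem with a short interval $pI$ around the action of $S$.

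\subsection{Symplectically degenerate maxima}\label{sec:sdm}
We call an isolated closed Reeb orbit $x$ in the class $\ff$ an \emph{SDM} if $\Delta(x)=0$ and $\HF_n(\varphi_x;\F_2)\neq0$. Such an orbit is simple by Section \ref{sec:disc}. We recall two facts.
\begin{itemize}
\item[(S1)] Let $x$ be isolated with $\Delta(x)=0$. Let $p$ be a prime such that no Floquet multiplier of $x$ is a primitive $p$th root of unity. If $\HF_n(\varphi_x^p;\F_2)\neq0$, then $x$ is an SDM; see \cite[Theorem 1.1 and Section 5]{GG10}.
\item[(S2)] The return map of an SDM is generated near $0\in\C^n$ by a one-periodic Hamiltonian $F_t$ with $F_t(0)=0$ and $F_t>0$ on a fixed punctured neighborhood of $0$. Moreover, for every $\eps>0$ there is a symplectic basis in whose Euclidean norm $\|d^2F_t(0)\|<\eps$ for all $t$; see \cite[Section 4]{Gi} and also \cite{Hi}.
\end{itemize}
In \cite{Gi} the action and the index have the opposite signs. We apply the result there to $\varphi_x^{-1}$, which turns the maximum into a minimum.

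The next proposition replaces the theorem of \cite{GHHM} used in \cite{GGM15}. Unlike that theorem, it keeps track of the homotopy class in $P$. The proof adapts the comparison argument of \cite{Gi} and the direct sum decomposition of \cite{GG09,He}.

\begin{Proposition}\label{prop:sdm}
If $Y_1$ contains an SDM, then for every large $k$ there is an interval $I$ such that $V^I_{n+2}(k)\neq0$ over $\Q$.
\end{Proposition}

\begin{proof}
\emph{Step 1: coordinates.} Let $x$ be the SDM, let $c$ be its period and let $F$ be as in (S2). There are coordinates $(\theta,w)\in S^1\times\C^n$ near $x$ in which
$$
\alpha=(c-F_\theta(w))\,d\theta+\lambda_0,
$$
where $\lambda_0$ is the radial primitive of the standard symplectic form; cf.\ \cite{HM}. Indeed, the two sides have the same return map, so we can identify neighborhoods of the orbits in such a way that their differentials agree. Their difference is then exact, because the periods agree, and Moser's argument removes it. The mean index of $x$ in these coordinates is zero by (S2). Since $\Delta(x)=0$, the coordinate trivialization is homotopic to the one from Section \ref{sec:floer}.

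Define $\rho_0\in(1,2)$ by $h'(\rho_0)=c$, and put
$$
v=\rho\,(c-F_\theta(w))-c\rho_0,\qquad W=\sqrt\rho\,w,\qquad \nu=v^2+|W|^2 .
$$
Then $\lambda=(c\rho_0+v)\,d\theta+\lambda_0(W)$. We have $H=H_0+G$, where
$$
H_0=h(\rho_0)+v,\qquad G=h(\rho)-h(\rho_0)-c(\rho-\rho_0)+\rho F_\theta(w).
$$
Fix $\nu_0<1/64$ so small that, on a neighborhood of $U=\{\nu\leq\nu_0\}$, the function $G$ is positive away from the circle $S=\{\nu=0\}$. It vanishes on $S$.

The Hamiltonian $H_0$ generates the rotation in $\theta$. Let $g$ be a function of $(v,W)$. Undoing the rotation identifies the orbits of $kH_0+g$ in $U$ in the class $\ff^k$ with the contractible one-periodic orbits of $g$. This preserves indices and shifts actions by $k(c\rho_0-h(\rho_0))$. In the rest of the proof we subtract this constant from all actions.

\emph{Step 2: an energy bound.} Let $\Sigma=\{\nu_0/2\leq\nu\leq\nu_0\}$. Consider Floer data for which, on $\Sigma$, the Hamiltonian is $kH_0+4\nu$ up to a constant and the almost complex structure is standard. We claim that every solution crossing $\Sigma$ has energy $E\geq e_0$, where $e_0>0$ depends neither on $k$ nor on the data outside $\Sigma$. The argument is that of \cite{Us,He}.

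After the rotation is undone, the part of the solution in $\Sigma$ solves the Floer equation for $4\nu$. The flow of $4\nu$ is $\dot\theta=8v$, $\dot W=8iW$. It preserves $\nu$ and has no one-periodic orbits in $\Sigma$, since $8|v|<1$ and $8\notin2\pi\Z$. Let $\Sigma'$ be a closed shell in the interior of $\Sigma$. By the Arzel\`a--Ascoli theorem, there is $c_1>0$ such that $\int|\p_su|^2dt\geq c_1$ whenever the loop $u(s,\cdot)$ meets $\Sigma'$. Hence $u^{-1}(\Sigma')$ has area at most $E/c_1$. The monotonicity lemma, applied to the graph of the solution at a point in the middle of $\Sigma'$, bounds the sum of this area and $E$ from below. The claim follows.

\emph{Step 3: a class which dies.} Fix $0<\delta<\min\{\nu_0/2,e_0/16\}$. Choose a smooth convex function $\kappa$ on $[0,\infty)$ with $\kappa(0)=\kappa'(0)=0$, $\kappa'>0$ on $(0,\infty)$ and $\kappa'=4$ on $[\delta,\infty)$. We take it so flat at $0$ that $\kappa(\nu)\leq G$ near $S$. Then $\kappa(\nu)\leq kG$ on a neighborhood of $U$ for all large $k$. Fix such a $k$.

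There is an admissible Hamiltonian $H_-\leq kH$ equal to $kH_0+\kappa(\nu)$ on $U$. The function $4\nu-\kappa(\nu)$ is constant for $\nu\geq\delta$. Extend it by this constant outside $U$ and add it to $H_-$. The result $H_1$ satisfies
$$
H_-\leq H_1\leq H_-+4\delta,\qquad H_1=kH_0+4\nu\ \text{ on }U .
$$
By Step 2, in intervals of length less than $e_0$ the complexes of $H_-$ and $H_1$ split into an inner summand, generated by the orbits in $U$, and an outer summand. The continuation map from $H_-$ to $H_1$ respects this splitting.

The inner orbits of $H_-$ other than $S$ have $v=0$ and $\kappa'(\nu)=\pi$. Their action is $\nu\kappa'(\nu)-\kappa(\nu)>0$. Fix a generic $\eps\in(e_0/3,e_0/2)$ and a small generic $\eta>0$. Then the inner summands of $\HF^{(-\eps,\eta)}(H_-)$ and $\HF^{(-\eta,\eta)}(H_-)$ both equal $\HF(H_-,S)$.

The only inner orbits of $H_1$ are those of $S$. Since $2\pi<8<4\pi$, they contribute in degrees $3n$ and $3n+1$, and $3n>n+1$. The shift by $4\delta$ for $H_-$ factors through the homology of $H_1$. Therefore
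\begin{equation}\label{eq:dies}
\HF_{n+1}(H_-,S)\subset\ker\Big(\HF^{(-\eps,\eta)}_{n+1}(H_-)\to\HF_{n+1}^{(-\eps+4\delta,\,\eta+4\delta)}(H_-)\Big).
\end{equation}

\emph{Step 4: the class is non-zero for $kH$.} By (S2), choose a symplectic basis whose norm $\|\cdot\|$ satisfies $\|d^2F_\theta(0)\|<1/k$. Since $\rho-\rho_0=O(|v|+|W|^2)$, near $S$ we have
$$
kG\leq Q:=Av^2+\|W\|^2
$$
for a large constant $A$. Take an admissible $H_+\geq kH$ equal to $kH_0+Q$ near $S$.

The circle $S$ is uniformly isolated as a set of contractible one-periodic orbits of $(1-s)\kappa(\nu)+sQ$, $s\in[0,1]$. Indeed, $v$ is conserved and $\dot\theta=2v\big((1-s)\kappa'(\nu)+sA\big)$, so a contractible orbit has $v=0$. Then $W(t)$ is an orbit of $(1-s)\kappa(|W|^2)+s\|W\|^2$. Near the origin the Hessian of this function has norm less than $2\pi$ in the chosen basis. By Yorke's estimate \cite{Yo}, $W(t)$ is constant, and hence zero. The same argument applies to $sQ$ for $0<s\leq 1$. Thus $\HF(H_+,S)$ is the local homology of a small Morse--Bott minimum, and $\HF_{n+1}(H_+,S)=\Q$.

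For small $\eta$, every slice of a continuation solution of energy less than $2\eta$ is close to an orbit of an intermediate Hamiltonian. A solution starting near $S$ therefore stays near $S$. So the component $\HF(H_-,S)\to\HF(H_+,S)$ of the continuation map in the interval $(-\eta,\eta)$ is the local continuation map. The latter is an isomorphism by uniform isolation; see \cite[Section 3]{Gi} and \cite[Section 2.3]{McL}. Since $H_-\leq kH\leq H_+$, some $e\in\HF_{n+1}(H_-,S)$ has non-zero image in $V_{n+1}^{(-\eta,\eta)}(k)$.

View $e$ as a class in $\HF^{(-\eps,\eta)}_{n+1}(H_-)$. Its image in $V_{n+1}^{(-\eps+4\delta,\,\eta)}(k)$ is non-zero, because $-\eps+4\delta<-\eta$. By \eqref{eq:dies}, its image in $V_{n+1}^{(-\eps+4\delta,\,\eta+4\delta)}(k)$ is zero. The long exact sequence now gives $V_{n+2}^{(\eta,\,\eta+4\delta)}(k)\neq0$.
\end{proof}

\section{Proofs of the main theorems}

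\subsection{Floer homology of the iterations}
We start with two consequences of the existence of the circle action. The first is proved by the sandwich method of \cite{BPS}.

\begin{Lemma}\label{lem:top}
For every $k\geq1$ there is an interval $I$ with $V^I_{n+1}(k)\neq0$ over $\Q$.
\end{Lemma}

\begin{proof}
Set $H^s=h(r/s)$ for $s\in[s_-,s_+]$, so that $H^{s_+}\leq H\leq H^{s_-}$. The orbits of $kH^s$ in $\ff^k$ fill the two levels $r=s\tau$ with $h'(\tau)=s$, and their action is $k(s\tau-h(\tau))$. The smaller solution $\tau$ is the local maximum of $s\tau-h(\tau)$, where this function is at least $s$. The larger one is its minimum, which is negative because $h(\rho_1)>s_+\rho_1$.

Let $I=(a,\infty)$ with $0<a<ks_-$. The continuation map from $\HF^I(kH^{s_+};\ff^k)$ to $\HF^I(kH^{s_-};\ff^k)$ is then an isomorphism, and it factors through $V^I(k)$. Both groups equal the local homology of the lower level. The loop $\psi_{-kt}$ preserves our trivializations and turns this level into the Morse--Bott minimum of $k(h(r/s)-r)$. This minimum remains isolated as a set of contractible orbits when the function is scaled down. Hence the homology in degree $n+1$ is $H_{2n+1}(P;\Q)\neq0$.
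\end{proof}

\begin{Lemma}\label{lem:shift}
Let $C_0=\max_Z|H-r|$, let $k,k'\geq1$ and let $\ell>2C_0|k-k'|$. Over any field, the shift map $V_d^I(k)\to V_d^{I+\ell}(k)$ factors through $V_d^{I'}(k')$ for some interval $I'$.
\end{Lemma}

\begin{proof}
We compare the iterations $l$ and $l+j$, where $l\geq1$ and $j\geq0$. Let $\beta_1,\beta_2\geq0$ be functions of integral one supported in $(0,1/2)$ and $(1/2,1)$, respectively. Set
$$
G=l\beta_1H,\qquad G'=l\beta_1H+j\beta_2\,r,\qquad G''=l\beta_1H+j\beta_2H .
$$
The Hamiltonians $G$ and $G''$ are time reparametrizations of $lH$ and $(l+j)H$, so they compute $V(l)$ and $V(l+j)$. Both $G'$ and $G''$ are admissible for the class $\ff^{l+j}$.

Let $\Psi_t$ be the loop of rotations generated by $j\beta_2r$. It preserves $\lambda$, $J_0$ and the trivializations, and it is the identity for $t$ in the support of $\beta_1$. Hence $\gamma(t)\mapsto\Psi_t\gamma(t)$ identifies the Floer complex of $G$ in $\ff^l$ with that of $G'$ in $\ff^{l+j}$, preserving action and degree. Finally, $\int\max|G'_t-G''_t|\,dt\leq jC_0$. The continuation maps between $G'$ and $G''$ thus raise the action by at most $jC_0$, and their compositions in both orders are the shift maps by $2jC_0$.
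\end{proof}

\subsection{Prime classes and orbits with non-zero mean index}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
The set $Y_1$ is finite. Let $p$ be a large prime, and suppose that $Y_p$ contains no simple orbit. Then $Y_p=\{x^p\mid x\in Y_1\}$. As $p$ is large, each $y\in Y_p$ has either $\Delta(y)=0$ or $|\Delta(y)|>2n+3$. By \eqref{eq:index}, $V_{n+2}^I(p)=0$ for all $I$.

By Lemma \ref{lem:top}, some circle has non-zero rational local homology in degree $n+1$. By \eqref{eq:index}, it is $S^+_{x^p}$ for some $x\in Y_1$ with $\Delta(x)=0$. The group $\HF_*(\varphi_x^p)$ is supported in $[-n,n]$, so \eqref{eq:return} gives $\HF_n(\varphi_x^p)\neq0$ over $\Q$, and hence over $\F_2$. By (S1), $x$ is an SDM. For large $p$ this contradicts Proposition \ref{prop:sdm}.
\end{proof}

We turn to part (a). A simple orbit has at most one iterate in $\ff^k$. So if some $Y_k$ is infinite, then $\CN_\alpha(kb)=\infty$ and there is nothing to prove. \emph{From now on we assume that all $Y_k$ are finite.}

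\begin{Lemma}\label{lem:seed}
For some $m\geq1$ there is a circle $S_0$ of orbits of $mH$ in $\ff^m$ with mean index $\Delta_0>0$ and $\HF(mH,S_0;\Q)\neq0$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:top}, a circle coming from some $x\in Y_1$ has non-zero rational homology in degree $n+1$. By \eqref{eq:index}, $\Delta(x)\geq0$. If $\Delta(x)>0$, take $m=1$. Otherwise the circle is $S_x^+$, and $x$ is an SDM by \eqref{eq:return}. For a large $m$, Proposition \ref{prop:sdm} then gives a circle with non-zero rational homology in degree $n+2$. Its mean index is at least $1$.
\end{proof}

\subsection{Propagation to neighboring iterations}
Fix $m$, $S_0$ and $\Delta_0$ as in Lemma \ref{lem:seed}, and set $N_q=|Y_{mq}|$. The next proposition is the main step of the proof.

\begin{Proposition}\label{prop:main}
There is a constant $\gamma\in(0,1/2]$ such that for every odd prime $p$ there are numbers $r_{p,d}\geq0$, $d\in\Z$, with the following properties.
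\begin{enumerate}
\item $\sum_dr_{p,d}=\gamma p$.
\item $r_{p,d}=0$ unless $|d-p\Delta_0|\leq(2n+4)N_p$.
\item For every integer $q$ with $|q-p|<r_{p,d}$, some $y\in Y_{mq}$ has $|\Delta(y)-d|\leq n+1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $a_0$ be the action of $S_0$. Choose $\delta_0>0$ so that $a_0$ is the only action value of $mH$ in the class $\ff^m$ which lies in $[a_0-\delta_0,a_0+\delta_0]$. These numbers do not depend on $p$. We work over $\F_p$. By the universal coefficient theorem, $\HF(mH,S_0;\F_p)\neq0$.

Take a small one-periodic perturbation of $mH$ with non-degenerate $p$th iteration in the class $\ff^{mp}$. Let $C$ and $\hat C$ be the Floer and Tate complexes of this iteration. Each generator comes from one of finitely many circles, and we assign to it the action of that circle. If the perturbation is small enough, (T1) holds for this filtration and $H_*(C^I)=V^I_*(mp)$. Moreover, when $I$ contains only one action value, $\hat C^I$ is the direct sum of the local Tate complexes of the circles with that action.

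\emph{Step 1: localization by degree.} Consider the union of the intervals
$$
[\Delta(y)-n-2,\ \Delta(y)+n+2],\qquad y\in Y_{mp}.
$$
Let $D$ be the set of integers in the connected component containing $p\Delta_0$. Then
\begin{equation}\label{eq:D}
|d-p\Delta_0|\leq(2n+4)N_p\quad\text{for all }d\in D .
\end{equation}
Set $B=\bigoplus_{d\in D}C_d$. By \eqref{eq:index}, for each circle $B$ contains either all of its generators or none of them. Furthermore, the index of a generator in $B$ differs by more than one from that of any generator outside $B$. Hence $B$ is a direct summand of $(C,\p)$.

By (T2) and these gaps, the generators of index at least $\min D$ span a subcomplex of $\hat C$, and so do those of index greater than $\max D$. The quotient of the first subcomplex by the second is $\hat B=B\otimes\Lambda$. It is filtered by action and satisfies (T2). Its graded pieces are sums of local Tate complexes, and the complex of the $p$th iterate of $S_0$ is among them.

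\emph{Step 2: a persistent Tate class.} By \eqref{eq:tate} and the long exact sequence, $\hat B^I$ is acyclic whenever $I$ does not contain the action of a fixed circle. The only action of a fixed circle within distance $p\delta_0$ of $pa_0$ is $pa_0$ itself. For $0<s<p\delta_0$, set
$$
I_s=(pa_0-p\delta_0+s,\ pa_0+s).
$$
The homology of $\hat B^{I_s}$ is then that of the graded piece at $pa_0$, which is non-zero by \eqref{eq:tate}. For $s<s'$, the shift map $\hat B^{I_s}\to\hat B^{I_{s'}}$ has acyclic kernel and cokernel, so it is an isomorphism in homology.

\emph{Step 3: the lengths of bars.} For $d\in D$, let $\ell_d\in[0,\infty]$ be the supremum of all $\ell>0$ such that the shift map $V_d^I(mp)\to V_d^{I+\ell}(mp)$ is non-zero for some $I$. Set $\ell_d=0$ if there is no such $\ell$. We claim that
\begin{equation}\label{eq:sum}
\sum_{d\in D}\ell_d\geq p\delta_0 .
\end{equation}

Suppose not, and write $D=\{d_1<\dots<d_j\}$. Choose generic numbers $0<s_0<\dots<s_j<p\delta_0$ with $s_i-s_{i-1}>\ell_{d_i}$. Let $z$ be a cycle in $\hat B^{I_{s_{i-1}}}$ involving only generators of index at least $d_i$. By (T2), its component of index $d_i$ is a $\p$-cycle. By the choice of $s_i$, the image of this component in $\hat B^{I_{s_i}}$ is a $\p$-boundary. Subtract from the image of $z$ the Tate differential of a corresponding primitive, which has index $d_i+1$. By (T2) again, we obtain a homologous cycle involving only generators of index greater than $d_i$.

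Applying this for $i=1,\dots,j$, we see that every cycle in $\hat B^{I_{s_0}}$ becomes a boundary in $\hat B^{I_{s_j}}$. This contradicts Step 2 and proves \eqref{eq:sum}.

\emph{Step 4: conclusion.} Set $\gamma=\min\{1/2,\,\delta_0/(2mC_0)\}$. By \eqref{eq:sum}, we can choose $0\leq r_{p,d}\leq\ell_d/(2mC_0)$ for $d\in D$ with sum $\gamma p$. Set $r_{p,d}=0$ for $d\notin D$. Then (1) holds, and (2) follows from \eqref{eq:D}. If $|q-p|<r_{p,d}$, then $q>p/2$, and some shift map in degree $d$ by $\ell>2C_0|mq-mp|$ is non-zero. By Lemma \ref{lem:shift}, $V_d^{I'}(mq)\neq0$ for some $I'$. Now (3) follows from \eqref{eq:index}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(a): counting the orbits}\label{sec:count}
In this section $p$ and $q$ denote primes, $K$ is large, and $c_1,c_2,c_3$ are positive constants independent of $K$. By the prime number theorem, $[K,2K]$ contains at least $K/(2\ln K)$ primes. By the Brun--Titchmarsh inequality \cite{MV}, an interval $(x,x+y]$ with $y>1$ contains at most $2y/\ln y$ primes. We first show that
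\begin{equation}\label{eq:count}
\sum_{K/2<q<3K}N_q\geq c_1\frac{K^{3/2}}{\ln K}.
\end{equation}
This is clear if at least $K/(8\ln K)$ primes $p\in[K,2K]$ have $N_p\geq\sqrt K$. So assume that fewer primes have this property.

Call a prime $p\in[K,2K]$ \emph{sparse} if for some $t\in(0,K]$ the interval $(p-t,p+t)$ contains fewer than $t/(24\ln K)$ primes. Choose one such interval for each sparse prime, and pass to a minimal subfamily with the same union. These intervals lie in $(0,3K)$ and cover each point at most twice, so the sum of their radii is at most $3K$. Hence there are at most $K/(8\ln K)$ sparse primes.

It follows that at least $K/(4\ln K)$ primes $p\in[K,2K]$ are not sparse and satisfy $N_p<\sqrt K$. Consider the triples $(p,d,q)$ in which $p$ is such a prime and $|q-p|<r_{p,d}$. Since $r_{p,d}\leq p/2\leq K$, we have $K/2<q<3K$. By Proposition \ref{prop:main}(1), each $p$ occurs in at least
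$$
\sum_d\frac{r_{p,d}}{24\ln K}\geq\frac{\gamma K}{24\ln K}
$$
triples. Thus there are at least $\gamma K^2/(96\ln^2K)$ triples.

For a given $d$, Proposition \ref{prop:main}(2) confines $p$ to an interval of length $(4n+8)\sqrt K/\Delta_0$. This is where $\Delta_0\neq0$ is used. Such an interval contains at most $c_2\sqrt K/\ln K$ primes. Therefore the triples give at least $c_3K^{3/2}/\ln K$ distinct pairs $(d,q)$. By Proposition \ref{prop:main}(3), a given $q$ occurs in at most $(2n+3)N_q$ pairs. This proves \eqref{eq:count}.

It remains to pass to simple orbits. Let $q>m$ and $y\in Y_{mq}$. Then $y$ is an iterate of a simple orbit $z\in Y_l$, where $l$ divides $mq$. If $q$ does not divide $l$, then $l$ divides $m$. For each $q$, this happens for at most $N'=\sum_{l|m}|Y_l|$ orbits $y$. Otherwise $q$ is the only prime factor of $l$ greater than $m$, so $z$ determines both $q$ and $y$. Consequently,
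$$
\CN_\alpha(3mbK)\geq\sum_{K/2<q<3K}(N_q-N')\geq c_1\frac{K^{3/2}}{\ln K}-3N'K .
$$
Taking $K=T/(3mb)$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:ham}}
Let $2n$ be the dimension of the manifold and let $H$ be a one-periodic Hamiltonian generating $\varphi$. Let $V(k)$ be the filtered Floer homology of the $k$th iteration of $H$ for contractible loops, and let $Y_k$ be the set of contractible $k$-periodic orbits up to time shift. We may assume that all $Y_k$ are finite. The ingredients of the previous proof are available, as follows.

The estimate \eqref{eq:index} becomes $|\mu-\Delta(y)|\leq n$, and \eqref{eq:tate} holds for $\Z_p$-orbits of isolated periodic points by \cite{ShZ}. Lemma \ref{lem:shift} holds with $C_0=\max|H|$, because the iterations $l$ and $l+j$ differ by $j$ periods of $H$.

Next, the total rational Floer homology is non-zero in degree $n$. So some fixed point $x$ has non-zero rational local homology in this degree, and $\Delta(x)\geq0$. If $\Delta(x)=0$, then $x$ is a symplectically degenerate maximum. By \cite[Section 4]{Gi}, we can then choose $H$ equal near $x$ to a Hamiltonian $F$ as in (S2). The proof of Proposition \ref{prop:sdm}, with the variables $(\theta,v)$ omitted and $n+1$ replaced by $n$, shows that $V^I_{n+1}(m)\neq0$ over $\Q$ for large $m$ and some $I$; cf.\ \cite[Proposition 4.7]{Gi}. In either case we obtain a periodic orbit with positive mean index and non-zero rational local homology, as in Lemma \ref{lem:seed}.

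The proof of Proposition \ref{prop:main} and the derivation of \eqref{eq:count} use nothing else, and they apply without change. Finally, for a prime $q>m$, the minimal period of an orbit in $Y_{mq}$ either divides $m$ or is divisible by $q$. We may assume that $\varphi^m$ has finitely many fixed points, and the last paragraph of Section \ref{sec:count} then gives the theorem. \qed

\end{document}
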